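\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\HH{\mathcal{H}}
\newcommand\TT{\mathcal{T}}
\newcommand\FF{\mathcal{F}}
\newcommand\KK{\mathcal{K}}
\newcommand\dd{\,\mathrm{d}}
\newcommand\one{\mathbf{1}}
\newcommand\eps{\varepsilon}
\newcommand\Id{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Lip}{Lip}
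\DeclareMathOperator{\dive}{div}

\title{Boundary Measurements for the Obstacle Problem\\ Determine Rough Anisotropic Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Dirichlet-to-Neumann map of the classical obstacle problem determines the domain, the anisotropic coefficient, and a strictly superharmonic obstacle simultaneously, up to a change of variables, in every dimension $d\ge2$. The coefficient only has to be bounded, measurable, symmetric, and uniformly elliptic, and to have the weak unique continuation property. This includes all Lipschitz Riemannian metrics and Lipschitz coefficients with jumps across unknown interfaces. Apart from a rigid vertical displacement of the obstacle, inputs and observations are confined to an open part of the boundary that meets every boundary component. The proof shows that the data determine the convex hull of the Poisson embedding of the contact set and that the points of the free boundary are extreme points of this hull. It uses neither the smoothness of free boundaries nor any uniqueness theorem for the linear Calder\'on problem.
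\end{abstract}

\section{Introduction and summary of results}\label{sec:1}

We study the identification of an unknown medium from boundary measurements for the obstacle problem
\begin{equation}\label{eq:OP}\tag{OP}
y\in\KK_f,\qquad \int_\Omega A\nabla y\cdot\nabla(v-y)+\rho\,(v-y)\dd x\ge0\qquad\forall v\in\KK_f,
\end{equation}
where
\[
\KK_f:=\{v\in H^1(\Omega)\mid v\ge0\text{ a.e.\ in }\Omega,\ v=f\text{ on }\partial\Omega\}.
\]
Here, $\Omega$ is a Lipschitz domain in $\R^d$ or in a manifold of dimension $d\ge2$, $A$ is bounded, symmetric, and uniformly elliptic, and $\rho$ and $f$ are positive (see Section~\ref{sec:2}). If $-\dive(A\nabla\psi)=\rho$, then $u=y+\psi$ is the deflection of a membrane of stiffness $A$ that is stretched over the obstacle $\psi$, and $y$ is the gap between the two. We observe the flux $\Lambda(f)=A\nabla y\cdot\nu$ on an open set $\Gamma\subset\partial\Omega$ for boundary values $f=t+g$. The constant $t>0$ moves the obstacle vertically, and $g$ is an arbitrarily small perturbation supported in $\Gamma$.

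We obtain two main results. Both require that $\Gamma$ meets every component of $\partial\Omega$ and that $\dive(A\nabla\,\cdot\,)$ has the weak unique continuation property. First, two media $(\Omega_j,A_j,\rho_j)$, $j=1,2$, with the same data are related by a locally bi-Lipschitz homeomorphism $\Phi\colon\Omega_1\to\Omega_2$ that fixes $\Gamma$ and satisfies
\begin{equation}\label{eq:gauge}
A_2\circ\Phi=\frac{D\Phi\,A_1\,D\Phi^\top}{|\det D\Phi|},\qquad
\rho_2\circ\Phi=\frac{\rho_1}{|\det D\Phi|}\qquad\text{a.e.\ in }\Omega_1.
\end{equation}
Second, the Cauchy data of the deflection $u$ determine the membrane and the obstacle up to the same change of variables. For $d\ge3$, a compact manifold with a Lipschitz metric is thus determined up to isometry, together with the obstacle on it. The precise statements are Theorems~\ref{th:main} and~\ref{th:membrane} and Corollary~\ref{cor:metric}.

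Let us describe what was known before. Lewy \cite{Lewy} reconstructed an obstacle from the contact sets of its vertical translates. The question of whether boundary measurements determine the obstacle was raised by C\^arstea, Lassas, Lu, Oksanen, and Zhao \cite{CLLOZ}, whose paper is the closest to ours. They answer it affirmatively for the Euclidean Laplacian on a known smooth domain, strictly superharmonic obstacles of class $C^{2,1}$, and data on the whole boundary. In a parabolic version, they also recover a smooth scalar coefficient, which is found first by linear theory. For coefficient identification from interior data, see \cite{HKS}, and for inverse Signorini problems, see \cite{Zhao}. These works leave open whether the obstacle can be recovered when the surrounding anisotropic medium is unknown.

For large $t$, there is no contact, and our data contain the local Dirichlet-to-Neumann map of the linear equation. Recovering $A$ from this map is the anisotropic Calder\'on problem. With full data, it is solved in the plane for bounded measurable coefficients \cite{ALP}. For $d\ge3$, uniqueness is classical for real-analytic metrics \cite{LassasUhlmann}, and it has recently been announced for smooth metrics with data on one boundary patch \cite{OAIsmooth}; see also \cite{LocalLin} and, for piecewise constant coefficients, \cite{Piecewise}. For bounded measurable coefficients, a counterexample has been announced in \cite{OAIrough}. It is well known that smooth nonlinear terms can make such problems easier \cite{FO,LLLS}. We are, however, not aware of a uniqueness theorem for general Lipschitz anisotropic coefficients in dimension $d\ge3$, either for the linear equation or for the obstacle problem. The present paper provides one for the obstacle problem, and it needs no regularity at all beyond unique continuation.

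The argument runs as follows. The derivative of $\Lambda$ is the Dirichlet-to-Neumann map of $\Omega$ with the contact set as a grounded inclusion. By comparing such derivatives, one can read off from the data whether a perturbation $g$ makes the contact set shrink. We show that there are many perturbations with this property, even for measurable coefficients (Proposition~\ref{prop:steer}). By duality, the data then determine which solutions of the linear equation are nonnegative on the contact set (Proposition~\ref{prop:positivity}). Equivalently, they determine the closed convex hull of the image of the contact set under the Poisson embedding. Free boundary points are extreme points of this hull, and every point of $\Omega$ lies on the free boundary for some $t$. This yields the map $\Phi$.

Several ingredients are not ours. The differentiation of obstacle problems goes back to Mignot \cite{Mignot}, and the linearization of $\Lambda$ on the noncontact set is the starting point of \cite{CLLOZ}. We express the derivative by orthogonal projections, localize these with cut-off functions, and use an energy inequality to pass from weak to strong convergence, as Christof and Wachsmuth do in \cite[Sections~4 and~6]{CW}. The growth estimates in Section~\ref{sec:3} are due to Blank and Hao \cite{BlankHao}, and Lemma~\ref{lem:improve} adapts an argument of Caffarelli \cite{Caffarelli}. Lemma~\ref{lem:converse} is an instance of the method of localized potentials \cite{Gebauer,HarrachUllrich}. The Poisson embedding, and its use together with Runge approximation, are due to Lassas, Liimatainen, and Salo \cite{LLS}. The new step is the recovery of this embedding from the motion of the contact set.

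The paper is arranged as follows. Section~\ref{sec:2} contains the setting and the linear theory, and Section~\ref{sec:3} the required properties of \eqref{eq:OP}. Section~\ref{sec:4} develops the consequences of unique continuation for a single medium. In Section~\ref{sec:5}, we compare two media and construct $\Phi$. Section~\ref{sec:6} establishes \eqref{eq:gauge}, and Section~\ref{sec:7} applies the result to membranes and Riemannian metrics.

\section{Notation and basic concepts}\label{sec:2}

By $M$, we denote a smooth connected Riemannian manifold without boundary of dimension $d\ge2$. The reader may think of $M=\R^d$. The metric of $M$ only serves to define gradients, transposes, determinants, the volume $\mathrm{d}x$, and the distance. Balls $B_r(x)$ are always so small that normal coordinates on them are $2$-bi-Lipschitz. A \emph{Lipschitz domain} is a connected, relatively compact, open set with nonempty boundary that locally lies on one side of a Lipschitz graph. We write $v^\pm:=\max(\pm v,0)$ and denote interior and closure by $\inte$ and $\cl$. The letters $c$ and $C$ stand for positive constants.

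\begin{definition}[medium]\label{def:medium}
A medium is a quadruple $(M,\Omega,A,\rho)$ such that
\begin{enumerate}
\item $\Omega\subset M$ is a Lipschitz domain;
\item $A$ is a measurable field of symmetric endomorphisms of $TM$ with $\lambda^{-1}\Id\le A\le\lambda\Id$ for some $\lambda\ge1$;
\item $\rho\in L^\infty(\Omega)$ has a positive essential infimum on every compact subset of $\Omega$.
\end{enumerate}
\end{definition}

Given a medium, we put
\[
L:=-\dive(A\nabla\,\cdot\,),\qquad a(v,w):=\int_\Omega A\nabla v\cdot\nabla w\dd x,\qquad \|v\|_a:=a(v,v)^{1/2}.
\]
A function is called \emph{harmonic} in an open set $O$ if it belongs to $H^1_{\mathrm{loc}}(O)$ and solves $Lv=0$ there. We always use continuous representatives when they exist. The space $H_0^1(\Omega)$ carries the inner product $a$. For open $D\subset\Omega$, we regard $H_0^1(D)$ as a closed subspace of it and denote the orthogonal projection onto this subspace by $\Pi_D$.

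\begin{definition}[unique continuation]
A medium has the weak unique continuation property (UCP) if every harmonic function on a connected open set $O\subset M$ that vanishes on a nonempty open subset vanishes on $O$.
\end{definition}

\begin{remark}\label{rem:UCP}
The UCP holds in each of the following cases:
\begin{itemize}
\item $A$ is locally Lipschitz \cite{AKS,GarofaloLin}. A coefficient that is Lipschitz on $\bar\Omega$ can be extended to $M$ with this property.
\item $A$ is Lipschitz on each of finitely many Lipschitz domains with disjoint closures and on the complement of the union of these closures. Indeed, a solution that vanishes on one side of an interface locally solves the equation whose coefficient is a Lipschitz extension from the other side.
\item $d=2$, without any further condition \cite{Alessandrini}.
\end{itemize}
For $d\ge3$, it can fail for H\"older continuous coefficients \cite{Miller}.
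\end{remark}

We use the following standard facts. For (F1)--(F3), see \cite[Chapter~8]{GT}. For (F5), see \cite{LSW} and, in the plane, \cite{KenigNi}. On a manifold, the bounds in (F5) follow by comparison with the Green function of a coordinate ball.

\begin{enumerate}[label=(F\arabic*)]
\item Let $B_{2r}=B_{2r}(x)\subset\Omega$ and $0\le v\in H^1(B_{2r})$. If $Lv\le0$, then
\[
r^{d/2}\|v\|_{L^\infty(B_r)}+r\|\nabla v\|_{L^2(B_r)}\le C\|v\|_{L^2(B_{2r})}.
\]
If $Lv$ is bounded, then $\sup_{B_r}v\le C(\inf_{B_r}v+r^2\|Lv\|_{L^\infty(B_{2r})})$. The constant is independent of $x$, $r$, and $v$, and the ratio $2$ can be replaced by any fixed ratio greater than one.
\item If $v\in H^1(\Omega)$ has Lipschitz boundary values and $Lv$ is bounded, then $v\in C(\bar\Omega)$. The same holds on balls.
\item If $O\subset\Omega$ is open and $v\in C(\bar O)\cap H^1_{\mathrm{loc}}(O)$ satisfies $Lv\ge0$ in $O$ and $v\ge0$ on $\partial O$, then $v\ge0$ in $O$. A continuous nonnegative supersolution on a connected open set is either positive or identically zero.
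\item If $D\subset\Omega$ is open and $v\in H^1(\Omega)\cap C(\bar\Omega)$ vanishes on $\bar\Omega\setminus D$, then $v\in H_0^1(D)$.
\item There is a positive symmetric Green function $G$, continuous off the diagonal, such that $G(\cdot,z)$ is harmonic in $\Omega\setminus\{z\}$ and tends to zero at $\partial\Omega$. For $\varphi\in L^\infty(\Omega)$, the function $G\varphi:=\int_\Omega G(\cdot,z)\varphi(z)\dd z$ is the continuous solution of $Lv=\varphi$ in $H_0^1(\Omega)$. For every compact $E\subset\Omega$, we have
\[
c\,\omega(\dist(x,z))\le G(x,z)\le C\,\omega(\dist(x,z))\qquad\forall x,z\in E,
\]
where $\omega(s):=s^{2-d}$ for $d\ge3$ and $\omega(s):=\log(2+1/s)$ for $d=2$.
\end{enumerate}

\begin{definition}[Dirichlet problems with a grounded inclusion]\label{def:HD}
Let $D\subset\Omega$ be open with $\Omega\setminus D$ compact. Given $g\in\Lip(\partial\Omega)$, choose a Lipschitz extension $\tilde g$ that vanishes near $\Omega\setminus D$. We denote by $\HH_Dg$ the unique element of $\tilde g+H_0^1(D)$ that is $a$-orthogonal to $H_0^1(D)$, and we set
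\[
Q_D(g,h):=a(\HH_Dg,\HH_Dh),\qquad \HH:=\HH_\Omega.
\]
\end{definition}

By (F4), $\HH_Dg$ does not depend on the choice of $\tilde g$. It vanishes a.e.\ on $\Omega\setminus D$, and so does its gradient. Since $\HH_Dg$ minimizes the energy in $\tilde g+H_0^1(D)$, the inclusion $D\subset D'$ implies $Q_{D'}(g,g)\le Q_D(g,g)$.

\begin{lemma}[projection formula]\label{lem:proj}
Let $D$ be as in Definition~\ref{def:HD}, and let $\zeta\in C_c^\infty(\Omega)$ equal one near $\Omega\setminus D$. Then, for all $g,h\in\Lip(\partial\Omega)$,
\begin{gather}
\HH h-\HH_Dh=(\Id-\Pi_D)(\zeta\HH h),\label{eq:proj1}\\
Q_D(g,h)-Q_\Omega(g,h)=a(\HH g-\HH_Dg,\HH h-\HH_Dh)=-a(\HH_Dg,\zeta\HH h).\label{eq:proj2}
\end{gather}
\end{lemma}

\begin{proof}
By (F4), $(1-\zeta)\HH h-\HH_Dh\in H_0^1(D)$. As $\HH h-\HH_Dh\in H_0^1(\Omega)$ is orthogonal to $H_0^1(D)$, this proves \eqref{eq:proj1}. Further, $a(\HH_Dg,\HH h)=Q_\Omega(g,h)$ because $\HH_Dg-\HH g\in H_0^1(\Omega)$. Expanding gives the first identity in \eqref{eq:proj2}. The second follows from $a(\HH_Dg,\zeta\HH h)=a(\HH_Dg,\HH h-\HH_Dh)$.
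\end{proof}

\section{Preliminaries on the obstacle problem}\label{sec:3}

The results of this section do not depend on unique continuation.

\begin{assumption}[standing assumption for Section~\ref{sec:3}]
$(M,\Omega,A,\rho)$ is a medium.
\end{assumption}

We call $f\in\Lip(\partial\Omega)$ \emph{admissible} if $\min f>0$. Positive numbers $t$ are identified with constant admissible functions.

\begin{proposition}[solvability and comparison]\label{prop:solv}
For every admissible $f$, problem \eqref{eq:OP} has a unique solution $y_f$. It is continuous on $\bar\Omega$ and satisfies $Ly_f=-\theta_f$ for a function $\theta_f$ with $\rho\one_{\{y_f>0\}}\le\theta_f\le\rho$. If $f'$ is admissible, $s\ge0$, and $f\le f'+s$, then $y_f\le y_{f'}+s$. Moreover, $y_f\le\max f$. The same statements hold on balls in $\Omega$.
\end{proposition}

\begin{proof}
These are the classical existence theorem, the Lewy--Stampacchia inequality, and the comparison principle, combined with (F2) and (F3); see \cite[Chapters~4 and~5]{Rodrigues} and \cite{BlankHao}.
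\end{proof}

We denote the contact set and its complement by
\[
K(f):=\{x\in\Omega\mid y_f(x)=0\},\qquad D(f):=\Omega\setminus K(f).
\]
The set $K(f)$ is compact and decreases when $f$ increases. The next two lemmas are essentially contained in \cite{BlankHao}. We give short proofs in the form in which we need them.

\begin{lemma}[nondegeneracy]\label{lem:nondeg}
For every compact $E\subset\Omega$, there are $r_E,\delta_E>0$ such that the following holds for $x\in E$ and $0<r\le r_E$. The ball $B_{4r}(x)$ is relatively compact in $\Omega$, and every continuous $y\in H^1(B_r(x))$ with $0\le y\le\delta_Er^2$ and $-Ly\ge\rho\one_{\{y>0\}}$ satisfies $y(x)=0$.
\end{lemma}

\begin{proof}
Choose $r_E$ such that all the balls $B_{4r}(x)$ lie in one compact subset of $\Omega$, on which $\rho\ge\rho_0>0$. Put $m:=\sup_{B_r}y$, all balls being centered at $x$. We test the inequality with a cut-off function that is supported in $B_{3r/4}$ and equals one on $B_{r/2}$. By (F1), this gives
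\[
\rho_0\,|\{y>0\}\cap B_{r/2}|\le Cr^{d/2-1}\|\nabla y\|_{L^2(B_{3r/4})}\le Cm\,r^{d-2}.
\]
A second application of (F1) yields
\[
\sup_{B_{r/4}}y\le Cr^{-d/2}\,m\,|\{y>0\}\cap B_{r/2}|^{1/2}\le C_0\,m\,(m/r^2)^{1/2}.
\]
If $m\le\delta_Er^2$ and $16C_0\delta_E^{1/2}\le1$, then the right-hand side is at most $\delta_E(r/4)^2$. Iteration shows that $y(x)=0$.
\end{proof}

\begin{lemma}[geometry and stability of contact sets]\label{lem:contact}
Let $f$ be admissible.
\begin{enumerate}
\item\label{c:i} For every $x\in\Omega\cap\partial D(f)$, there are $c>0$ and, for all small $r>0$, points $z_r$ with $\dist(z_r,x)\le r$ and $\dist(z_r,K(f))\ge cr$.
\item\label{c:ii} The set $\Omega\cap\partial D(f)$ has measure zero, and $\theta_f=\rho\one_{D(f)}$ a.e.
\item\label{c:iii} If $x\in\inte K(f)$, then $x\in\inte K(f')$ for all admissible $f'$ that are uniformly close enough to $f$. Every $x\in\Omega$ belongs to $\inte K(t)$ for all small $t>0$.
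\item\label{c:iv} If $t>\max G\rho$, then $y_t=t-G\rho$ and $K(t)=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
For \ref{c:i}, apply Lemma~\ref{lem:nondeg} with radius $r/2$ at a point of $D(f)\cap B_{r/2}(x)$. This gives $z_r\in B_r(x)$ with $y_f(z_r)\ge cr^2$. The Harnack inequality in (F1), centered at a nearest point of $K(f)$, gives $y_f(z_r)\le C\dist(z_r,K(f))^2$, and \ref{c:i} follows. In particular, $\Omega\cap\partial D(f)$ has no density points. Since $\theta_f=-Ly_f=0$ in $\inte K(f)$, we obtain \ref{c:ii}.

If $y_f=0$ on a small ball $B_{2r}(x)$, then $y_{f'}\le\|f'-f\|_\infty$ there. For $f'$ close to $f$, Lemma~\ref{lem:nondeg} shows that $y_{f'}=0$ on $B_r(x)$. The second claim in \ref{c:iii} follows in the same way from $y_t\le t$. Finally, under the condition in \ref{c:iv}, the function $t-G\rho$ is positive and solves \eqref{eq:OP}.
\end{proof}

The following lemma turns an approximate lower bound into an exact one. The usual barrier for this purpose is a quadratic polynomial. For measurable coefficients, we use the solution of a small obstacle problem instead.

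\begin{lemma}[improvement of positivity]\label{lem:improve}
Let $f$ be admissible, let $E\subset\Omega$ be compact, and let $x\in E\cap D(f)$, $0<r\le r_E$, and $B:=B_r(x)$. Suppose that $w\in H^1(B)\cap C(\bar B)$ satisfies
\[
Lw\ge0\ \text{ in }B\cap D(f),\qquad w\ge0\ \text{ on }\bar B\cap K(f),\qquad w\ge y_f-\delta_Er^2\ \text{ on }\bar B.
\]
Then $w(x)\ge y_f(x)$.
\end{lemma}

\begin{proof}
Let $q$ solve the obstacle problem on $B$ with boundary value $\delta_Er^2$. Then $0\le q\le\delta_Er^2$ and $Lq\ge-\rho$, and Lemma~\ref{lem:nondeg} gives $q(x)=0$. As $Ly_f=-\rho$ in $D(f)$, the function $w-y_f+q$ is a supersolution in $B\cap D(f)$. It is nonnegative on $\partial B$ and on $\bar B\cap K(f)$. By (F3), it is nonnegative at $x$.
\end{proof}

We can now define the measurements.

\begin{definition}[Dirichlet-to-Neumann map]
For admissible $f$ and $g\in\Lip(\partial\Omega)$, we set
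\[
\Lambda(f)[g]:=a(y_f,\tilde g)+\int_\Omega\theta_f\,\tilde g\dd x,
\]
where $\tilde g\in H^1(\Omega)$ is any extension of $g$.
\end{definition}

The value is independent of the extension since $Ly_f=-\theta_f$. The choice $\tilde g=\HH g$ gives
\begin{equation}\label{eq:moment}
\Lambda(f)[g]=Q_\Omega(f,g)+\int_\Omega\theta_f\,\HH g\dd x.
\end{equation}

We call an admissible $f$ \emph{generic} if
\[
H_0^1(D(f))=\bigcap_{s>0}H_0^1(D(f+s)).
\]
If $f$ is admissible or zero, then $f+s$ is generic for all but countably many $s>0$. Indeed, the spaces $H_0^1(D(f+s))$ increase with $s$, and their jumps are mutually orthogonal subspaces of a separable Hilbert space.

\begin{proposition}[linearization]\label{prop:deriv}
Let $f$ be generic, and let $g,h\in\Lip(\partial\Omega)$. Then, as $\eps\downarrow0$,
\[
\frac{y_{f+\eps h}-y_f}{\eps}\to\HH_{D(f)}h\ \text{ in }H^1(\Omega),\qquad
\frac{\Lambda(f+\eps h)[g]-\Lambda(f)[g]}{\eps}\to Q_{D(f)}(h,g).
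\]
\end{proposition}

\begin{proof}
Denote the first quotient by $w_\eps$. Let $\tilde g$ and $\tilde h$ be Lipschitz extensions that vanish near $K(f)$. Since $y_{f+\eps h}\to y_f$ uniformly, the difference $\theta_{f+\eps h}-\theta_f$ vanishes on any given compact subset of $\bar\Omega\setminus K(f)$ for small $\eps$. By Lemma~\ref{lem:contact}\ref{c:ii}, its product with $w_\eps$ is nonnegative. Hence, for small $\eps$,
\begin{equation}\label{eq:energy}
a(w_\eps,w_\eps-\tilde h)=-\frac1\eps\int_\Omega(\theta_{f+\eps h}-\theta_f)(w_\eps-\tilde h)\dd x\le0.
\end{equation}
Thus, $w_\eps$ is bounded in $H^1(\Omega)$. Let $w$ be a weak limit point. It is harmonic in $D(f)$. If $\eps\|h\|_\infty\le s$, then $w_\eps-\tilde h$ vanishes on $\partial\Omega\cup K(f+s)$ and belongs to $H_0^1(D(f+s))$ by (F4). As $f$ is generic, it follows that $w-\tilde h\in H_0^1(D(f))$. Therefore $w=\HH_{D(f)}h$, and the whole family converges weakly. By \eqref{eq:energy},
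\[
\|w_\eps-w\|_a^2\le a(w_\eps,\tilde h)-2a(w_\eps,w)+a(w,w)\to a(w,\tilde h-w)=0.
\]
The second quotient equals $a(w_\eps,\tilde g)$ for small $\eps$, and it converges to $a(w,\tilde g)=Q_{D(f)}(h,g)$.
\end{proof}

\section{Auxiliary results on Runge approximation and the motion of contact sets}\label{sec:4}

We next examine what can be achieved with boundary values supported in $\Gamma$.

\begin{assumption}[standing assumptions for Section~\ref{sec:4}]\label{ass:4}~
\begin{itemize}
\item $(M,\Omega,A,\rho)$ is a medium with the UCP;
\item $\Gamma\subset\partial\Omega$ is relatively open and meets every connected component of $\partial\Omega$;
\item $\TT$ is the space of Lipschitz functions with compact support in $\Gamma$, extended by zero to $\partial\Omega$.
\end{itemize}
\end{assumption}

An open set $O\subset\Omega$ is called \emph{accessible} if, for each of its components $O'$, there is a connected open set $U\subset M$ with $\emptyset\ne U\cap\partial\Omega\subset\Gamma$ and $U\cap\Omega\subset O'$. Since $d\ge2$, accessibility is preserved when one removes a point, or a closed ball $\bar B_r$ with $\bar B_{2r}\subset O$.

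\begin{lemma}[accessible sets]\label{lem:access}~
\begin{enumerate}
\item\label{a:i} For every admissible $f$, the set $D(f)$ is accessible and has finitely many components.
\item\label{a:ii} Let $O$ be accessible, and let $S\subset O$ and $E\subset\Omega\setminus O$ be compact. Then there are $r>0$ and an accessible set $O_0$ with $S\subset O_0\subset\{x\in O\mid\dist(x,E)>r\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $O'$ be a component of $D(f)$. Its closure meets $\partial\Omega$, because otherwise the subsolution $y_f$ would vanish on $\partial O'$ and hence in $O'$. Every boundary point of $\Omega$ has arbitrarily small neighborhoods $U$ for which $U\cap\Omega$ is a connected subset of $D(f)$. Consequently, $\bar O'\cap\partial\Omega$ is open and closed in $\partial\Omega$, and these sets are disjoint for different components. Each of them contains one of the finitely many components of $\partial\Omega$ and therefore meets $\Gamma$. This proves \ref{a:i}.

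For \ref{a:ii}, let $O_r$ be the union of the accessible components of $\{x\in O\mid\dist(x,E)>r\}$. These open sets increase as $r\downarrow0$. Every $x\in O$ can be joined within $O$ to a set $U\cap\Omega$ as in the definition of accessibility. After shrinking $U$, this set is connected, and both it and the path have positive distance from $E$. So the sets $O_r$ cover $O$, and one of them contains $S$.
\end{proof}

\begin{proposition}[Runge approximation]\label{prop:runge}
Let $D\subset\Omega$ be open with $\Omega\setminus D$ compact. Let $E\subset\Omega$ be compact, and let $O\subset D\setminus E$ be accessible. Suppose that $v\in H_0^1(D)$ is harmonic in $D\setminus S$ for a compact set $S\subset O$. Then there are an open neighborhood $N$ of $E$, relatively compact in $\Omega$ and disjoint from $S$, and $g_k\in\TT$ such that
\[
\HH_Dg_k\to v\qquad\text{in }H^1(N)\text{ and in }L^\infty(N).
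\]
\end{proposition}

\begin{proof}
Choose $r$ and $O_0$ as in Lemma~\ref{lem:access}\ref{a:ii}, with $r$ so small that $N_0:=\{\dist(\cdot,E)<r\}$ is relatively compact in $\Omega$. Suppose that $\xi\in L^2(N_0)$ is orthogonal to $\HH_Dg$ for all $g\in\TT$. Let $p\in H_0^1(D)$ solve
\[
a(p,\eta)=\int_{N_0}\xi\eta\dd x\qquad\forall\eta\in H_0^1(D),
\]
and extend $p$ by zero to $M$. Consider a component $O'$ of $O_0$ with an associated set $U$. If $\eta\in C_c^\infty(U)$, then $g:=\eta|_{\partial\Omega}$ belongs to $\TT$ and $\eta-\HH_Dg\in H_0^1(D)$. As $\eta=0$ on $N_0$, we get
\[
a(p,\eta)=a(p,\eta-\HH_Dg)=\int_{N_0}\xi\,(\eta-\HH_Dg)\dd x=0.
\]
Thus, $p$ is harmonic in $U$ and vanishes in the nonempty open set $U\setminus\bar\Omega$. It is also harmonic in $O'$. By the UCP, it vanishes in $U$ and then in $O'$. Hence $p=0$ in the neighborhood $O_0$ of $S$, which implies $p\in H_0^1(D\setminus S)$. Therefore $\int_{N_0}\xi v\dd x=a(p,v)=0$. This shows that there are $g_k\in\TT$ with $e_k:=v-\HH_Dg_k\to0$ in $L^2(N_0)$.

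The function $e_k$ is harmonic in $D\cap N_0$, and $\eta e_k\in H_0^1(D\cap N_0)$ for all $\eta\in C_c^\infty(N_0)$. For $\eta\ge0$ and $\kappa>0$, we may therefore test with $\eta\min(e_k^+/\kappa,1)$. This gives
\[
\int_{N_0}\min(e_k^+/\kappa,1)\,A\nabla e_k\cdot\nabla\eta\dd x\le0.
\]
Letting $\kappa\downarrow0$, we see that $Le_k^+\le0$ in all of $N_0$. The same holds for $e_k^-$. Now (F1) yields the assertion with $N:=\{\dist(\cdot,E)<r/2\}$.
\end{proof}

We draw three conclusions from Proposition~\ref{prop:runge}. The first is a converse to the monotonicity of $Q_D$.

\begin{lemma}[testing for inclusions]\label{lem:converse}
Let $D,D'\subset\Omega$ be open sets with compact complements $K,K'$ in $\Omega$, and let $D$ be accessible. If $Q_{D'}(g,g)\le Q_D(g,g)$ for all $g\in\TT$, then $D\cap\inte K'=\emptyset$.
\end{lemma}

\begin{proof}
Otherwise, there is a ball $B=B_r(x)$ with $\bar B_{2r}(x)\subset D\cap\inte K'$. Choose $v\in C_c^\infty(B_{2r}(x))$ equal to one near $\bar B$. We apply Proposition~\ref{prop:runge} on the whole domain $\Omega$ with $E=K\cup\bar B$ and $O=D\setminus\bar B$. It provides $g_k\in\TT$ with $\HH g_k\to v$ in $H^1(N)$. Let $\zeta\in C_c^\infty(N\setminus\supp v)$ equal one near $K$. Since $\HH_{D'}g_k=0$ on $B$, the Poincar\'e inequality, the hypothesis, and Lemma~\ref{lem:proj} give
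\[
\|\HH g_k\|_{L^2(B)}\le C\|\HH g_k-\HH_{D'}g_k\|_a\le C\|\HH g_k-\HH_Dg_k\|_a\le C\|\zeta\HH g_k\|_a.
\]
The left-hand side tends to $|B|^{1/2}$ and the right-hand side to zero, a contradiction.
\end{proof}

The second conclusion will identify free boundary points as extreme points.

\begin{lemma}[representing measures of free boundary points]\label{lem:extreme}
Let $f$ be admissible and $x\in\Omega\cap\partial D(f)$. If $\mu$ is a Borel probability measure on $K(f)$ with $\int\HH g\dd\mu=\HH g(x)$ for all $g\in\TT$, then $\mu$ is the Dirac measure at $x$.
\end{lemma}

\begin{proof}
Let $\varphi\in C_c(D(f))$. By Proposition~\ref{prop:runge}, applied on $\Omega$ with $E=K(f)$ and $O=D(f)$, the function $G\varphi$ is a uniform limit on $K(f)$ of functions $\HH g$ with $g\in\TT$. Hence $\int G\varphi\dd\mu=G\varphi(x)$. Fubini's theorem and the continuity of $G$ imply
\[
\int_{K(f)}\frac{G(z,x')}{G(z,x)}\dd\mu(x')=1\qquad\forall z\in D(f).
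\]
We insert the points $z_r$ of Lemma~\ref{lem:contact}\ref{c:i}. By (F5), the integrand is at most $C\omega(cr)/\omega(r)$, which is bounded. For $x'\ne x$, it tends to zero as $r\downarrow0$. Dominated convergence gives $\mu(\{x\})=1$.
\end{proof}

The third conclusion is the key point. A perturbation supported in $\Gamma$ changes sign in general. Nevertheless, many such perturbations cause no new contact anywhere.

\begin{proposition}[perturbations that shrink the contact set]\label{prop:steer}
Let $t>0$ be such that $K:=K(t)$ is nonempty, and put $D:=D(t)$. Let $0\le\varphi\in C_c(D)$ be such that $\varphi$ does not vanish identically on any component of $D$. Let $v\in H_0^1(D)$ solve $Lv=\varphi$ in $D$. Then there are an open neighborhood $N$ of $K$, disjoint from $\supp\varphi$, functions $g_k\in\TT$, and numbers $\eps_k>0$ such that
\[
\HH_Dg_k\to v\ \text{ in }H^1(N)\qquad\text{and}\qquad D\subset D(t+\eps g_k)\quad\forall\eps\in(0,\eps_k).
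\]
\end{proposition}

\begin{proof}
Take $N$ and $g_k$ from Proposition~\ref{prop:runge}, applied with $E=K$, $O=D$, and $S=\supp\varphi$. Choose a compact neighborhood $E'$ of $K$ and $0<r\le r_{E'}$ such that $\bar B_r(x)\subset N$ for all $x\in E'$. We abbreviate $y:=y_t$ and $\delta:=\delta_{E'}$.

The function $v$ is continuous and positive in $D$, and it vanishes a.e.\ on $K$. The set $\bar N\cap\{y\ge\delta r^2/2\}$ is a compact subset of $D$, so there is $m>0$ with $mv\ge y$ on this set. It follows that $mv\ge y-\delta r^2/2$ a.e.\ in $N$. After discarding finitely many $k$, the convergence in $L^\infty(N)$ yields
\begin{equation}\label{eq:almost}
m\,\HH_Dg_k\ge y-\delta r^2\qquad\text{a.e.\ in }N.
\end{equation}

Fix $g:=g_k$, let $\eps>0$ be so small that $t+\eps g$ is admissible, and put $w:=(y_{t+\eps g}-y)/\eps$. Then $w\in H^1(\Omega)\cap C(\bar\Omega)$ satisfies
\[
Lw=(\rho-\theta_{t+\eps g})/\eps\ge0\ \text{ in }D,\qquad w\ge0\ \text{ on }K,\qquad w=g\ \text{ on }\partial\Omega.
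\]
We claim that $w\ge\HH_Dg$. Write $\HH_Dg$ as the $H^1$-limit of $\tilde g+\eta_n$, where $\tilde g$ is as in Definition~\ref{def:HD} and $\eta_n\in C_c^\infty(D)$. By (F4), $(w-\tilde g-\eta_n)^-\in H_0^1(D)$, and hence $(w-\HH_Dg)^-\in H_0^1(D)$. Testing the inequality $L(w-\HH_Dg)\ge0$ with this function shows that it vanishes, as claimed.

Together with \eqref{eq:almost}, we obtain $mw\ge y-\delta r^2$ in $N$. Lemma~\ref{lem:improve}, applied to $mw$, gives $mw\ge y$ on $E'\cap D$. Thus, $y_{t+\eps g}=y+\eps w>0$ on $E'\cap D$. On $\Omega\setminus E'$, the function $y$ has a positive lower bound, and $y_{t+\eps g}\ge y-\eps\|g\|_\infty$ is positive there for small $\eps$.
\end{proof}

\section{Recovery of the Poisson embedding}\label{sec:5}

From now on, we consider two media with the same data. Objects that belong to the $j$-th medium carry an additional index $j$.

\begin{assumption}[standing assumptions for Sections~\ref{sec:5} and~\ref{sec:6}]\label{ass:5}~
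\begin{itemize}
\item $(M_j,\Omega_j,A_j,\rho_j)$, $j=1,2$, are media of dimension $d\ge2$ with the UCP;
\item $\Gamma$ is a relatively open subset of both $\partial\Omega_1$ and $\partial\Omega_2$ (identified by a locally bi-Lipschitz homeomorphism) that meets every component of each, and $\TT$ is as in Assumption~\ref{ass:4};
\item $\eps_0\colon(0,\infty)\to(0,\infty)$ is a continuous function with $\eps_0(t)\le t$, and
\[
\FF:=\{t+g\mid t>0,\ g\in\TT,\ \|g\|_\infty<\eps_0(t)\};
\]
\item the measurements agree, that is,
\begin{equation}\label{eq:data}
\Lambda_1(f)[g]=\Lambda_2(f)[g]\qquad\forall f\in\FF,\ g\in\TT.
\end{equation}
\end{itemize}
\end{assumption}

An expression $t+g$ is read as a function on either boundary. It is called generic if it is generic for both media.

\begin{lemma}[linearized data]\label{lem:lindata}
Let $f\in\FF$ be generic, $g\in\TT$, and $h\in\R+\TT$. Then
\[
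Q_{1,D_1(f)}(g,h)=Q_{2,D_2(f)}(g,h),\qquad Q_{1,\Omega_1}(g,h)=Q_{2,\Omega_2}(g,h),
\]
and
\begin{equation}\label{eq:mass}
\int_{\Omega_1}\rho_1\,\HH_1g\dd x=\int_{\Omega_2}\rho_2\,\HH_2g\dd x.
\end{equation}
\end{lemma}

\begin{proof}
For small $\eps$, we have $f+\eps h\in\FF$. The first identity follows from \eqref{eq:data}, Proposition~\ref{prop:deriv}, and the symmetry of the forms. A large constant $t$ is generic and satisfies $D_j(t)=\Omega_j$, which gives the second identity. For such a $t$, \eqref{eq:moment} and \eqref{eq:data} yield \eqref{eq:mass}.
\end{proof}

\begin{lemma}[transfer of inclusions]\label{lem:transfer}
Let $t>0$ be generic and $f\in\FF$. If $D_1(t)\subset D_1(f)$, then $\theta_{2,t}\le\theta_{2,f}$ a.e.\ in $\Omega_2$.
\end{lemma}

\begin{proof}
There are arbitrarily small $s>0$ such that $f+s$ is generic and belongs to $\FF$. For these $s$ and all $g\in\TT$, the inclusion $D_1(t)\subset D_1(f+s)$ gives
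\[
Q_{2,D_2(f+s)}(g,g)=Q_{1,D_1(f+s)}(g,g)\le Q_{1,D_1(t)}(g,g)=Q_{2,D_2(t)}(g,g).
\]
By Lemma~\ref{lem:converse}, $D_2(t)$ does not meet $\inte K_2(f+s)$. By Lemma~\ref{lem:contact}\ref{c:iii}, it does not meet $\inte K_2(f)$ either. The claim now follows from Lemma~\ref{lem:contact}\ref{c:ii}.
\end{proof}

Combining this with Proposition~\ref{prop:steer}, we find that the data determine which harmonic functions are nonnegative on the contact set.

\begin{proposition}[transfer of positivity]\label{prop:positivity}
Let $t>0$ be generic and $h\in\R+\TT$. Then
\[
\HH_1h\ge0\ \text{ on }\inte K_1(t)\qquad\Longleftrightarrow\qquad\HH_2h\ge0\ \text{ on }\inte K_2(t).
\]
\end{proposition}

\begin{proof}
By symmetry, it suffices to prove the implication from right to left, and we may assume that $K_1(t)\neq\emptyset$. By Lemma~\ref{lem:lindata}, the number
\[
b(g):=Q_{j,D_j(t)}(g,h)-Q_{j,\Omega_j}(g,h),\qquad g\in\TT,
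\]
does not depend on $j$. Formula \eqref{eq:moment} and Proposition~\ref{prop:deriv} for the second medium give
\begin{equation}\label{eq:b}
b(g)=\lim_{\eps\downarrow0}\frac1\eps\int_{\Omega_2}(\theta_{2,t+\eps g}-\theta_{2,t})\,\HH_2h\dd x.
\end{equation}
Let $\varphi$, $v$, $N$, and $g_k$ be as in Proposition~\ref{prop:steer} for the first medium. By Lemma~\ref{lem:transfer}, the difference $\theta_{2,t+\eps g_k}-\theta_{2,t}$ is nonnegative for small $\eps$. On $D_2(t)$, we have $\theta_{2,t}=\rho_2\ge\theta_{2,t+\eps g_k}$. Hence the difference vanishes a.e.\ outside $\inte K_2(t)$, and \eqref{eq:b} implies $b(g_k)\ge0$.

The rest of the proof takes place in the first medium, and we drop the index. Put $D:=D(t)$ and $w:=\HH h-\HH_Dh\in H_0^1(\Omega)$. Choose $\zeta\in C_c^\infty(N)$ equal to one near $K(t)$. By \eqref{eq:proj2},
\[
0\le b(g_k)=-a(\HH_Dg_k,\zeta\HH h)\to-a(v,\zeta\HH h).
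\]
Since $v\in H_0^1(D)$ and $\zeta=0$ on $\supp\varphi$, formula \eqref{eq:proj1} shows that the limit equals
\[
-a\big(v,\Pi_D(\zeta\HH h)\big)=-\int_D\varphi\,\Pi_D(\zeta\HH h)\dd x=\int_D\varphi\,w\dd x.
\]
The function $w$ does not depend on $\varphi$. As $D$ has finitely many components, every nonnegative element of $C_c(D)$ is a uniform limit of functions $\varphi$ of the above kind. It follows that $w\ge0$ a.e.\ in $D$.

Consequently, $\nabla w^-=0$ a.e.\ in $D$, whereas $\nabla\HH_Dh=0$ a.e.\ outside $D$. Thus,
\[
-\|w^-\|_a^2=a(w,w^-)=a(\HH h,w^-)-a(\HH_Dh,w^-)=0.
\]
So $w\ge0$ a.e.\ in $\Omega$. Since $w=\HH h$ a.e.\ on $K(t)$ and $\HH h$ is continuous, the proof is complete.
\end{proof}

Proposition~\ref{prop:positivity} concerns only generic $t$ and the interior of the contact set. To remove these restrictions, we introduce the compact sets
\[
Z_j(t):=\bigcap_{0<s<t}\cl\big(\inte K_j(s)\big),\qquad t>0.
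\]
They decrease with $t$, and they satisfy
\begin{equation}\label{eq:Z}
\inte K_j(t)\subset Z_j(t)\subset K_j(t),\qquad Z_j(t)=\bigcap_{0<s<t}Z_j(s).
\end{equation}
Here, the second inclusion holds because $y_{j,s}\to y_{j,t}$ as $s\uparrow t$. By Lemma~\ref{lem:contact}, the interiors of the sets $Z_j(t)$ cover $\Omega_j$, and $Z_j(t)$ is empty for large $t$. Hence
\[
\tau_j(x):=\max\{t>0\mid x\in Z_j(t)\}
\]
is well defined for every $x\in\Omega_j$. By Lemma~\ref{lem:contact}\ref{c:iii}, $x$ cannot be an interior point of $K_j(\tau_j(x))$. Therefore
\begin{equation}\label{eq:sweep}
x\in Z_j(\tau_j(x))\cap\partial D_j(\tau_j(x))\qquad\forall x\in\Omega_j.
\end{equation}

The \emph{Poisson embedding} of the $j$-th medium is the map
\[
P_j\colon\Omega_j\to\R^\TT,\qquad P_j(x):=(\HH_jg(x))_{g\in\TT},
\]
where $\R^\TT$ carries the product topology. It is continuous. It is also injective: given $x\ne x'$, apply Proposition~\ref{prop:runge} on $\Omega_j$ with $E=\{x,x'\}$, $O=\Omega_j\setminus E$, and a test function $v$ that equals one near $x$ and zero near $x'$.

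\begin{theorem}[recovery of the Poisson embedding]\label{th:poisson}
There is a homeomorphism $\Phi\colon\Omega_1\to\Omega_2$ such that
\[
(\HH_2g)\circ\Phi=\HH_1g\quad\forall g\in\TT,\qquad\Phi(Z_1(t))=Z_2(t)\quad\forall t>0.
\]
It extends continuously to $\Gamma$ by the identity.
\end{theorem}

\begin{proof}
We use the convention $\inf\emptyset=\infty$. Proposition~\ref{prop:positivity}, applied to $h=g-\kappa$ with $\kappa\in\R$, shows that the infimum of $\HH_jg$ over $\inte K_j(s)$ is independent of $j$ for generic $s$. Letting $s\uparrow t$ and using the compactness of the nested closures, we get
\[
\inf_{Z_1(t)}\HH_1g=\inf_{Z_2(t)}\HH_2g\qquad\forall g\in\TT,\ t>0.
\]
A continuous linear functional on $\R^\TT$ is a finite linear combination of coordinates. Its composition with $P_j$ equals $\HH_jg$ for some $g\in\TT$ that does not depend on $j$. By the separation theorem, $P_1(Z_1(t))$ and $P_2(Z_2(t))$ thus have the same closed convex hull $\mathcal C(t)$. For each $j$, this hull is the compact set of all points $(\int\HH_jg\dd\mu)_{g\in\TT}$ with a probability measure $\mu$ on $Z_j(t)$.

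Let $x\in\Omega_1$ and $t:=\tau_1(x)$. Suppose that $P_1(x)$ is the midpoint of two elements of $\mathcal C(t)$, represented by measures $\mu'$ and $\mu''$ on $Z_1(t)$. By \eqref{eq:Z}, \eqref{eq:sweep}, and Lemma~\ref{lem:extreme}, $(\mu'+\mu'')/2$ is the Dirac measure at $x$, and hence so are $\mu'$ and $\mu''$. Thus, $P_1(x)$ is an extreme point of $\mathcal C(t)$. Milman's theorem states that all extreme points of the closed convex hull of a compact set belong to that set, provided the hull is compact \cite[Theorem~3.25]{Rudin}. It yields $P_1(x)\in P_2(Z_2(\tau_1(x)))$.

As the sets $Z_2(t)$ decrease, it follows that $P_1(Z_1(t))\subset P_2(Z_2(t))$ for all $t$. By symmetry, equality holds. Hence $\Phi:=P_2^{-1}\circ P_1$ is a bijection that maps each compact set $Z_1(t)$ homeomorphically onto $Z_2(t)$. The interiors of these sets cover the domains, so $\Phi$ is a homeomorphism.

Finally, let $\Omega_1\ni x_n\to x\in\Gamma$. Every limit point $x'$ of $\Phi(x_n)$ lies in $\partial\Omega_2$. By (F2), it satisfies $g(x')=g(x)$ for all $g\in\TT$. This forces $x'=x$.
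\end{proof}

\section{Uniqueness of the medium}\label{sec:6}

It remains to show that the homeomorphism $\Phi$ of Theorem~\ref{th:poisson} transports $A$ and $\rho$. No differentiability of $\Phi$ is known at this stage, so we begin with objects that make sense for homeomorphisms. The second part of the next proof is the classical argument for isolated singularities; see \cite{SerrinWeinberger}.

\begin{lemma}[harmonic functions and Green functions]\label{lem:green}
If $v$ is harmonic in an open set $V\subset\Omega_2$, then $v\circ\Phi$ is harmonic in $\Phi^{-1}(V)$. Moreover, there is a constant $c_0>0$ such that
\[
G_2(\Phi(x),\Phi(z))=c_0\,G_1(x,z)\qquad\forall x,z\in\Omega_1.
\]
\end{lemma}

\begin{proof}
Let $B=B_r$ be a ball with $\bar B_{2r}\subset V$, and let $\chi\in C_c^\infty(B_{2r})$ equal one near $\bar B$. Proposition~\ref{prop:runge}, applied to $\chi v$ on $\Omega_2$ with $E=\bar B$ and $O=\Omega_2\setminus\bar B$, shows that $v$ is a uniform limit on $B$ of functions $\HH_2g_k$. Hence $v\circ\Phi$ is the uniform limit of $\HH_1g_k$ on $\Phi^{-1}(B)$. It is harmonic there by the Caccioppoli inequality.

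Now fix $z\in\Omega_1$, and put $p:=G_1(\cdot,z)$ and $\tilde p:=G_2(\Phi(\cdot),\Phi(z))$. Both functions are positive and harmonic in $\Omega_1\setminus\{z\}$ and tend to zero at $\partial\Omega_1$. Let $m:=\inf\tilde p/p$ and $R:=\tilde p-mp\ge0$. Suppose that $R(x_0)=\kappa p(x_0)$ for some $x_0\neq z$ and $\kappa>0$. For every small $r$, the maximum principle in $\Omega_1\setminus\bar B_r(z)$ shows that $R\ge\kappa p$ at some point of $\partial B_r(z)$. This sphere is connected, and the Harnack inequality for $R$ and $p$ gives $R\ge\kappa p/C$ on all of it, with $C$ independent of $r$. By the maximum principle, the last inequality holds outside $B_r(z)$. Letting $r\downarrow0$ contradicts the definition of $m$.

Thus, $\tilde p=m(z)p$ with $m(z)>0$. The symmetry of $G_1$ and $G_2$ shows that $m$ is constant.
\end{proof}

Next, we recover the solutions from the contact sets by summing over $t$, in the spirit of \cite{Lewy,CLLOZ}.

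\begin{lemma}[solutions]\label{lem:states}
We have $y_{2,t}\circ\Phi=y_{1,t}$ for all $t>0$. In particular, $(G_2\rho_2)\circ\Phi=G_1\rho_1$.
\end{lemma}

\begin{proof}
For $0<s<t$, put
\[
p_1:=y_{1,t}-y_{1,t-s},\qquad p_2:=y_{2,t+s}-y_{2,t}.
\]
Both functions are nonnegative and equal $s$ on the respective boundary. The function $p_1$ satisfies $L_1p_1=\theta_{1,t-s}-\theta_{1,t}\le0$ and vanishes on $Z_1(t)$. The function $p_2$ is harmonic in $\Omega_2\setminus Z_2(t)$, because $\theta_{2,t+s}=\theta_{2,t}=\rho_2$ a.e.\ outside $\inte K_2(t)$. By Lemma~\ref{lem:green} and Theorem~\ref{th:poisson}, $p_2\circ\Phi$ is harmonic in $\Omega_1\setminus Z_1(t)$, and it extends continuously to $\partial\Omega_1$ with the value $s$. Now (F3) gives $p_1\le p_2\circ\Phi$ in $\Omega_1$.

Given $t>0$ and $n\ge2$, we put $s:=t/n$ and add these inequalities at the levels $2s,3s,\dots,ns$. The result is
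\[
y_{1,t}-y_{1,s}\le(y_{2,t+s}-y_{2,2s})\circ\Phi.
\]
For $n\to\infty$, we obtain $y_{1,t}\le y_{2,t}\circ\Phi$. The reverse inequality follows by exchanging the media. The last claim is the case of large $t$; see Lemma~\ref{lem:contact}\ref{c:iv}.
\end{proof}

We also need a standard density property, which holds in every medium.

\begin{lemma}[density of potentials]\label{lem:density}
For every $v\in C_c^\infty(\Omega)$, there are $\varphi_k\in L^\infty(\Omega)$ such that $G(\rho\varphi_k)\to v$ uniformly and in $H_0^1(\Omega)$.
\end{lemma}

\begin{proof}
Let $e_k\in H_0^1(\Omega)$ solve
\[
a(e_k,\eta)+k\int_\Omega\rho\,e_k\eta\dd x=-a(v,\eta)\qquad\forall\eta\in H_0^1(\Omega).
\]
The choice $\eta=e_k$ shows that $e_k$ is bounded in $H_0^1(\Omega)$ and that $\int_\Omega\rho e_k^2\dd x\to0$. Hence $e_k$ converges weakly to zero, and $\|e_k\|_a^2\le-a(v,e_k)\to0$. For $\kappa>0$, the choice $\eta=\operatorname{sign}(e_k)(|e_k|-\kappa)^+$ gives $\|\eta\|_a^2\le C|\{|e_k|>\kappa\}|$. The Sobolev inequality and Stampacchia's iteration lemma \cite[Chapter~II, Lemma~B.1]{KS} then yield
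\[
\|e_k\|_{L^\infty(\Omega)}\le\kappa+C\,|\{|e_k|>\kappa\}|^\beta
\]
with $C,\beta>0$ independent of $k$ and $\kappa$. Thus, $e_k\to0$ in $L^\infty(\Omega)$. Since $L(v+e_k)=-k\rho e_k$, we may take $\varphi_k:=-ke_k$.
\end{proof}

We have now collected everything that is needed for our first main result.

\begin{theorem}[uniqueness of the medium]\label{th:main}
Under Assumption~\ref{ass:5}, there is a locally bi-Lipschitz homeomorphism $\Phi\colon\Omega_1\to\Omega_2$ that extends continuously to $\Gamma$ by the identity and satisfies
\[
A_2\circ\Phi=\frac{D\Phi\,A_1\,D\Phi^\top}{|\det D\Phi|},\qquad
\rho_2\circ\Phi=\frac{\rho_1}{|\det D\Phi|}\qquad\text{a.e.\ in }\Omega_1.
\]
If $d\ge3$, or if $\rho_1$ and $\rho_2$ are bounded away from zero, then $\Phi$ extends to a bi-Lipschitz homeomorphism from $\bar\Omega_1$ onto $\bar\Omega_2$.
\end{theorem}

\begin{proof}
Let $\Phi$ be the map from Theorem~\ref{th:poisson}. We proceed in three steps.

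\emph{Step 1: The measure.} Define a finite Borel measure on $\Omega_1$ by $\mu(E):=\int_{\Phi(E)}\rho_2\dd x$. Lemmas~\ref{lem:green} and~\ref{lem:states} give
\[
\int_{\Omega_1}G_1(x,z)\rho_1(z)\dd z=c_0\int_{\Omega_1}G_1(x,z)\dd\mu(z)\qquad\forall x\in\Omega_1.
\]
We multiply by $\rho_1\varphi$ with $\varphi\in L^\infty(\Omega_1)$ and integrate. By Fubini's theorem and Lemma~\ref{lem:density}, it follows that $\rho_1\dd x=c_0\mu$. Choose $g\in\TT$ with $g\ge0$ and $g\not\equiv0$. Then $\HH_1g=(\HH_2g)\circ\Phi$ is positive, and \eqref{eq:mass} shows that $c_0=1$. Thus, $\Phi$ pushes $\rho_1\dd x$ forward to $\rho_2\dd x$. In particular, $\Phi$ and $\Phi^{-1}$ preserve null sets.

\emph{Step 2: The energy.} For $\varphi\in L^\infty(\Omega_2)$, put $v:=G_2(\rho_2\varphi)$. By Step~1 and Lemma~\ref{lem:green}, we have $v\circ\Phi=G_1(\rho_1\,\varphi\circ\Phi)$. Therefore
\[
a_1(v\circ\Phi,v\circ\Phi)=\int_{\Omega_1}\rho_1\,(\varphi v)\circ\Phi\dd x=\int_{\Omega_2}\rho_2\,\varphi v\dd x=a_2(v,v).
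\]
These potentials form a vector space. By Lemma~\ref{lem:density} and polarization, we conclude that $v\circ\Phi\in H_0^1(\Omega_1)$ and
\begin{equation}\label{eq:iso}
a_1(v\circ\Phi,\eta\circ\Phi)=a_2(v,\eta)\qquad\forall v,\eta\in C_c^\infty(\Omega_2).
\end{equation}

\emph{Step 3: The coefficients.} In either medium, bounded $H^1$-functions satisfy
\[
\int_\Omega\eta\,A\nabla v\cdot\nabla v\dd x=a(v,\eta v)-\tfrac12a(v^2,\eta).
\]
Composition with $\Phi$ respects products. Hence \eqref{eq:iso} and Step~1 imply, for all $v,\eta\in C_c^\infty(\Omega_2)$,
\[
\int_{\Omega_1}(\eta\circ\Phi)\,A_1\nabla(v\circ\Phi)\cdot\nabla(v\circ\Phi)\dd x
=\int_{\Omega_1}(\eta\circ\Phi)\Big(\frac{A_2\nabla v\cdot\nabla v}{\rho_2}\circ\Phi\Big)\rho_1\dd x.
\]
The functions $\eta\circ\Phi$ are uniformly dense in $C_c(\Omega_1)$, so
\begin{equation}\label{eq:carre}
\frac{A_1\nabla(v\circ\Phi)\cdot\nabla(v\circ\Phi)}{\rho_1}=\frac{A_2\nabla v\cdot\nabla v}{\rho_2}\circ\Phi\qquad\text{a.e.\ in }\Omega_1.
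\end{equation}
The right-hand side is bounded. Taking localized coordinate functions for $v$, we see that $\Phi$ is locally Lipschitz. The same argument applies to $\Phi^{-1}$.

Step~1 and the change of variables formula now give $\rho_1=(\rho_2\circ\Phi)|\det D\Phi|$. The chain rule and \eqref{eq:carre}, used for localized coordinate functions and their pairwise sums, give
\[
D\Phi\,A_1\,D\Phi^\top/\rho_1=(A_2/\rho_2)\circ\Phi.
\]
These two identities are the asserted ones.

If $\rho_1$ and $\rho_2$ are bounded away from zero, then $|\det D\Phi|$ is bounded above and away from zero. For $d\ge3$, the same follows from $|\det D\Phi|^{d-2}=\det A_1/(\det A_2\circ\Phi)$. In both cases, $D\Phi$ and its inverse are bounded. In a Lipschitz domain, the inner distance is comparable to the ambient one. So $\Phi$ and $\Phi^{-1}$ are globally Lipschitz and extend to the closures.
\end{proof}

\begin{remark}~
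\begin{itemize}
\item The change of variables cannot be avoided. If two media are related by \eqref{eq:gauge} with a bi-Lipschitz map $\Phi\colon\bar\Omega_1\to\bar\Omega_2$ that fixes $\Gamma$, then $y_{2,f}\circ\Phi=y_{1,f}$ for all $f\in\FF$, and \eqref{eq:data} holds.
\item Theorem~\ref{th:main} does not settle the linear Calder\'on problem for Lipschitz metrics. Its proof depends on the values of $t$ for which contact occurs.
\item The UCP enters the proof of Theorem~\ref{th:main} only through Proposition~\ref{prop:runge}. We make no claim for media without this property, and we do not prove a stability estimate.
\end{itemize}
\end{remark}

\section{An application to the recovery of a membrane and its obstacle}\label{sec:7}

We finally return to the classical form of the obstacle problem, in which one observes the membrane rather than the gap.

\begin{assumption}[standing assumptions for Section~\ref{sec:7}]~
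\begin{itemize}
\item The first three items of Assumption~\ref{ass:5} hold;
\item $\psi_j\in H^1(\Omega_j)\cap C(\bar\Omega_j)$, $j=1,2$, satisfy $L_j\psi_j=\rho_j$, and $\psi_1=\psi_2$ on $\Gamma$.
\end{itemize}
\end{assumption}

For $f\in\FF$, the function $u_{j,f}:=\psi_j+y_{j,f}$ is the unique minimizer of $a_j(u,u)$ among all $u\in H^1(\Omega_j)$ with $u\ge\psi_j$ in $\Omega_j$ and $u=\psi_j+f$ on $\partial\Omega_j$. Its conormal flux is
\[
\Theta_j(f)[g]:=a_j(u_{j,f},\tilde g)-\int_{\Omega_j}(L_ju_{j,f})\,\tilde g\dd x=\Lambda_j(f)[g]+\Psi_j[g],
\]
where $\Psi_j[g]:=a_j(\psi_j,\tilde g)-\int_{\Omega_j}\rho_j\tilde g\dd x$ is the flux of the obstacle, which is not assumed to be known. Again, $\tilde g$ is any $H^1$-extension of $g$.

\begin{theorem}[simultaneous recovery of membrane and obstacle]\label{th:membrane}
If $\Theta_1(f)[g]=\Theta_2(f)[g]$ for all $f\in\FF$ and $g\in\TT$, then the conclusions of Theorem~\ref{th:main} hold, and $\psi_2\circ\Phi=\psi_1$.
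\end{theorem}

\begin{proof}
By \eqref{eq:moment} and Lemma~\ref{lem:contact},
\[
\Lambda_j(t)[g]=\int_{D_j(t)}\rho_j\,\HH_jg\dd x\to0\qquad\text{as }t\downarrow0.
\]
Hence $\Psi_1=\Psi_2$ on $\TT$. Subtracting this from the hypothesis gives \eqref{eq:data}, so Theorem~\ref{th:main} applies.

By \eqref{eq:gauge}, composition with $\Phi$ preserves the energy and $L_1(\psi_2\circ\Phi)=\rho_1$. Thus, the bounded function $e:=\psi_1-\psi_2\circ\Phi$ belongs to $H^1(\Omega_1)$ and is harmonic. It extends continuously to $\Gamma$ by zero. For $g\in\TT$, Theorem~\ref{th:poisson} and \eqref{eq:mass} give
\[
a_1(e,\HH_1g)=a_1(\psi_1,\HH_1g)-a_2(\psi_2,\HH_2g)=\Psi_1[g]-\Psi_2[g]=0.
\]
Let $U\subset M_1$ be a connected open set with $\emptyset\ne U\cap\partial\Omega_1\subset\Gamma$. For $\eta\in C_c^\infty(U)$, we have $\eta e\in H_0^1(\Omega_1)$ by (F4). Moreover, $a_1(e,\eta)=a_1(e,\HH_1g)=0$ with $g:=\eta|_{\partial\Omega_1}$. So the extension of $e$ by zero is harmonic in $U$. By the UCP, $e$ vanishes in $U$ and then in $\Omega_1$.
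\end{proof}

A Riemannian metric $\gamma$, written as an endomorphism field relative to the background metric, corresponds to the coefficient $A=(\det\gamma)^{1/2}\gamma^{-1}$. In this case, $L=-(\det\gamma)^{1/2}\Delta_\gamma$.

\begin{corollary}[Lipschitz metrics]\label{cor:metric}
For $j=1,2$, let $\bar\Omega_j$ be a compact connected smooth manifold with nonempty boundary and dimension $d\ge3$, and let $\gamma_j$ be a Lipschitz Riemannian metric on it. Let $\psi_j\in H^1(\Omega_j)\cap C(\bar\Omega_j)$ be such that $-\Delta_{\gamma_j}\psi_j$ is bounded and has a positive lower bound on every compact subset of $\Omega_j$. Let $\Gamma$ and $\FF$ be as in Assumption~\ref{ass:5}, and suppose that $\psi_1=\psi_2$ on $\Gamma$. If $\Theta_1(f)[g]=\Theta_2(f)[g]$ for all $f\in\FF$ and $g\in\TT$, then there is a bi-Lipschitz homeomorphism $\Phi\colon\bar\Omega_1\to\bar\Omega_2$ with
\[
\Phi|_\Gamma=\Id,\qquad\Phi^*\gamma_2=\gamma_1\ \text{ a.e.},\qquad\psi_2\circ\Phi=\psi_1.
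\]
\end{corollary}

\begin{proof}
Embed $\bar\Omega_j$ into its double and extend $\gamma_j$ as a Lipschitz metric. By Remark~\ref{rem:UCP}, the resulting media have the UCP, so Theorem~\ref{th:membrane} applies. Since $\gamma_j=(\det A_j)^{1/(d-2)}A_j^{-1}$, the first identity in \eqref{eq:gauge} is equivalent to $\Phi^*\gamma_2=\gamma_1$.
\end{proof}

\begin{remark}~
\begin{itemize}
\item If the domain and the coefficient are known, then $P_1=P_2$ and hence $\Phi=\Id$. In this special case, Theorem~\ref{th:membrane} extends \cite[Theorem~1]{CLLOZ} to rough anisotropic coefficients, rough obstacles, and local measurements.
\item The sign condition on $L\psi$ cannot simply be dropped. Where an obstacle is strictly subharmonic, it is never touched, and small changes of it there are invisible; see \cite[Section~1.1]{CLLOZ}.
\end{itemize}
\end{remark}

\end{document}
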